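\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\oX}{\overline{X}}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\RS}{RS}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\step}{step}
\DeclareMathOperator{\dist}{dist}

\title{Unlabeled sample compression schemes for\\ complexes of oriented matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
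The topes of an oriented matroid of VC-dimension $d$ have a proper unlabeled sample compression scheme of size $d$. We study how far this extends to complexes of oriented matroids (COMs). We prove that every COM, and in particular every ample class, has an unlabeled scheme of size at most $200d$. The scheme is improper, and this is unavoidable: we construct an ample class that has no proper unlabeled scheme of any size, and hence no representation map. The upper bound comes from a general procedure that removes labels and side information from a compression scheme at the cost of a constant factor. It follows that the labeled and unlabeled sample compression conjectures are equivalent, and that every class has an unlabeled scheme of size $O(d^2\log^2 d)$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A sample compression scheme, as defined by Littlestone and Warmuth \cite{LW}, keeps a few points of a labeled sample, from which all the labels can be recovered. In the most restrictive version only the points are kept, without their labels and without any additional bits.

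Let $U$ be a finite \emph{universe} and $\C\subseteq\{+,-\}^U$ a non-empty \emph{concept class}. A \emph{sample} is a vector $s\in\{+,-,0\}^U$, with \emph{support} $\underline{s}=\{e\in U\mid s(e)\neq0\}$. We write $s\le c$ if $c$ agrees with $s$ on $\underline{s}$. The samples with $s\le c$ for some $c\in\C$ are \emph{realizable}, and they form the set $\RS(\C)$.

\begin{defi}\label{def:scheme}
An \emph{unlabeled sample compression scheme} of size $k$ for $\C$ is a pair of maps
\[
\alpha:\RS(\C)\to\binom{U}{\le k},\qquad \beta:\alpha(\RS(\C))\to\{+,-\}^U,
\]
such that $\alpha(s)\subseteq\underline{s}$ and $s\le\beta(\alpha(s))$ for all $s\in\RS(\C)$. It is \emph{proper} if $\beta$ takes its values in $\C$.
\end{defi}

\noindent
\textit{Example:} Order $U$ linearly and read the non-zero signs of a sample $s$ from left to right, after an initial $-$. Let $A(s)$ be the set of elements at which the sign changes. For $V\subseteq U$, let $\step(V)$ be the vector that is $+$ at $e$ exactly when $|\{v\in V\mid v\le e\}|$ is odd. Then $s\le\step(A(s))$. For instance, $s=(0,+,+,0,-,+)$ gives $A(s)=\{2,5,6\}$, which is reconstructed as $(-,+,+,+,-,+)$. This is the familiar scheme for unions of intervals. For other classes it is in general neither small nor proper, but we shall use it for the samples with few sign changes.

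\medskip
In a \emph{labeled} scheme with \emph{kernel size} $k$ and a finite set $I$ of \emph{side information}, a sample $s\in\RS(\C)$ is compressed to a pair $\kappa(s)=(s',i)$, where $s'\le s$ has at most $k$ non-zero coordinates and $i\in I$. A map $\rho$ reconstructs a vector $\rho(s',i)\geq s$. An unlabeled scheme is a special case with $|I|=1$.

A set $W\subseteq U$ is \emph{shattered} by $\C$ if the restriction $\C|_W$ equals $\{+,-\}^W$. We denote the family of shattered sets by $\oX(\C)$, and the largest size of its members is the \emph{VC-dimension} $\vc(\C)$. Counting the samples on a shattered set shows that an unlabeled scheme has size at least $\vc(\C)$, and equality is not always attainable \cite{PT}.

The sample compression conjecture \cite{FW} asserts that classes of VC-dimension $d$ have schemes of size $O(d)$. The first general bound, $2^{O(d)}$, is due to Moran and Yehudayoff \cite{MY}. Recently Chernikov \cite{Che} obtained proper schemes of size $2^{O(d)}$, and Cai et al.\ \cite{Cai} obtained improper ones of size $O(d^2\log^2d)$. All these schemes use side information.

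More is known for geometric classes. Labeled schemes of size $d$ exist for ample classes \cite{MW} and, more generally, for the topes of complexes of oriented matroids (COMs) \cite{CKP}. Unlabeled schemes of size $d$ exist for affine hyperplane arrangements \cite{BL}, for maximum classes \cite{CCMW}, and for ample classes containing a maximum class of VC-dimension $d-1$ \cite{RR}. Marc \cite{Marc} constructed proper unlabeled schemes of size $d$ for oriented matroids (OMs), affine OMs, and COMs with a corner peeling. The unlabeled problem for general COMs is left open there. For ample classes it was raised in \cite{MW,CCMW}, where it takes the form of the existence of the \emph{representation maps} of Kuzmin and Warmuth \cite{KW}.

In this paper we remove the corner peeling hypothesis and show that every COM has an unlabeled scheme of size at most $200d$. More generally, we turn any labeled scheme with side information into an unlabeled one, losing only a constant factor. We are not aware of an earlier polynomial bound for unlabeled schemes of COMs, or even of ample classes. We then show that the theorem of \cite{Marc} itself is false for COMs: some ample class has no proper unlabeled scheme, however large the size is allowed to be. Thus properness has to be given up. We do not determine whether the constant $200$ can be lowered to $1$.

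\section{Preliminary definitions and first results}\label{sec:prelim}

\subsection{COMs and ample classes}

\noindent
\textbf{COMs:}
For $X,Y\in\{+,-,0\}^U$, the composition $X\circ Y$ agrees with $X$ on $\underline{X}$ and with $Y$ elsewhere. We say that $e$ separates $X$ and $Y$ if $X(e)=-Y(e)\neq0$. A \emph{COM} \cite{BCK} is a set $\LL\subseteq\{+,-,0\}^U$ such that, for all $X,Y\in\LL$:
\begin{itemize}
\item[\textbf{(FS)}] $X\circ-Y\in\LL$.
\item[\textbf{(SE)}] If $e$ separates $X$ and $Y$, then some $Z\in\LL$ vanishes at $e$ and agrees with $X\circ Y$ at all the elements that do not separate $X$ and $Y$.
\end{itemize}
OMs are the COMs that contain the zero vector. As usual we assume that COMs are simple, and we identify a COM with its class of \emph{topes} $\LL\cap\{+,-\}^U$. We shall use the following result.

\begin{thm}[Chepoi, Knauer, and Philibert \cite{CKP}]\label{thm:ckp}
The topes of a COM of VC-dimension $d$ have a labeled scheme with kernel size $d$ and no side information.
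\end{thm}

\noindent
\textbf{Ample classes:}
A \emph{$W$-cube} is a set of the form $\{+,-\}^W\times\{b\}$ with $b\in\{+,-\}^{U\setminus W}$. A class is \emph{ample} (also called lopsided or extremal) if it contains a $W$-cube for every set $W$ that it shatters. Ample classes are the topes of the COMs all of whose faces are cubes \cite{BCK}.

For an open convex set $K\subseteq\R^U$, let $\sgn(K)$ be the class of sign vectors of those points of $K$ that have no zero coordinate. The next lemma goes back to Lawrence \cite{Law}.

\begin{lem}\label{lem:convex}
Let $K\subseteq\R^U$ be non-empty, open and convex. Then $\sgn(K)$ is ample. It shatters $W$ if and only if some point of $K$ vanishes on $W$, and in this case some point of $K$ has zero set exactly $W$.
\end{lem}
\begin{proof}
If $W$ is shattered, the projection of $K$ to $\R^W$ meets every open orthant. Hence no non-zero linear form is non-negative on this projection, and by convexity it contains the origin. Conversely, a point of $K$ that vanishes on $W$ can be perturbed inside $K$ so that its zero set is exactly $W$. Perturbing it further on $W$ gives a $W$-cube in $\sgn(K)$.
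\end{proof}

We also need a way to enlarge an ample class.

\begin{lem}\label{lem:glue}
Let $\A\subseteq\{+,-\}^U$ be ample, $V\subseteq U$, and $\D=\A|_V$. Assume that $\D\times\{b\}\subseteq\A$ for some $b\in\{+,-\}^{U\setminus V}$. If $\C\subseteq\{+,-\}^V$ is ample and contains $\D$, then $\A'=\A\cup(\C\times\{b\})$ is ample.
\end{lem}
\begin{proof}
Let $\A'$ shatter $W$. If $W\subseteq V$, then $W$ is shattered by $\A'|_V=\C$, so $\C\times\{b\}$ contains a $W$-cube. Otherwise, the patterns on $W$ that differ from $b$ somewhere on $W\setminus V$ must be realized by $\A$. In particular, $\D$ shatters $W\cap V$, so the remaining patterns are realized by $\D\times\{b\}\subseteq\A$. Thus $\A$ shatters $W$ and contains a $W$-cube.
\end{proof}

\subsection{Decoders}

When the size of a proper scheme is not restricted, only its reconstructor matters.

\begin{defi}
A \emph{decoder} of $\C$ is a map $\beta:2^U\to\C$ such that for all $W\subseteq U$ and $c\in\C$ there is a set $V\subseteq W$ with $\beta(V)|_W=c|_W$.
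\end{defi}

The reconstructor of a proper unlabeled scheme, extended by arbitrary concepts to all of $2^U$, is a decoder. On shattered sets a decoder has no freedom to waste, as the next lemma shows. It is a form of the condition of Szab\'o and Welzl \cite{SW} for unique sink orientations; see also \cite{CCMW}.

\begin{lem}\label{lem:uso}
Let $\beta$ be a decoder of $\C$, and let $N\subseteq Y\in\oX(\C)$. Then the concepts $\beta(V)$ with $N\subseteq V\subseteq Y$ have pairwise distinct restrictions to $Y\setminus N$.
\end{lem}
\begin{proof}
For every shattered $W$, the map $V\mapsto\beta(V)|_W$ from $2^W$ to $\{+,-\}^W$ is surjective, hence bijective. Put $A=Y\setminus N$ and fix $t\in\{+,-\}^A$. For each $N'\subseteq N$, exactly $2^{|N'|}$ sets $V\subseteq A\cup N'$ satisfy $\beta(V)|_A=t$. By inclusion--exclusion, the number of sets $V$ with $N\subseteq V\subseteq Y$ and $\beta(V)|_A=t$ is $\sum_{N'\subseteq N}(-1)^{|N\setminus N'|}2^{|N'|}=1$.
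\end{proof}

\subsection{Types and messages}\label{sec:types}

We now show how a choice of unlabeled points can carry additional information. The underlying principle is known from model theory: a concept of a class of bounded VC-dimension cannot alternate many times along a sequence whose subsequences all look alike \cite{Sim}. We need a quantitative version of it.

In this subsection $U$ is linearly ordered, $k\ge1$, $\vc(\C)\le k$, and $I$ is a non-empty set with $|I|\le2^k$. Put
\[
r=99k,\qquad n=199k,\qquad \Phi=\sum_{j=0}^k\binom nj\le(199\,\mathrm{e})^k.
\]
For $V=\{v_1<\dots<v_l\}$ and $c\in\C$, let $c[V]$ be the word $c(v_1)\cdots c(v_l)$. The \emph{type} of $V$ is the set of words $\tp(V)=\{c[V]\mid c\in\C\}$. If $|V|\le n$, then $|\tp(V)|\le\Phi$ by the Sauer--Shelah lemma \cite{Sau}. We call $V$ \emph{plain} if $\tp(V)$ contains the alternating word ${+}{-}{+}{-}\cdots$ of length $|V|$.

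A \emph{message} is a triple $(J,t,i)$ with $J\subseteq\{1,\dots,n\}$, $|J|\le k$, $t\in\{+,-\}^J$ and $i\in I$. There are at most $4^k\Phi$ messages.

A \emph{frame} is a tuple $(B,T,c,i)$ with $T\subseteq B\subseteq U$, $|T|\le k$, $c\in\C$ and $i\in I$, such that $B\setminus T$ is the union of $r$ disjoint pairs, each formed by two elements that are consecutive in $B$ and have opposite signs in $c$. Note that $|B|\le n$. The \emph{candidates} of the frame are the $4^r$ sets $V$ with $T\subseteq V\subseteq B$. The \emph{correct message} of a candidate $V$ consists of the positions of the elements of $T$ in $V$, their signs in $c$, and $i$.

\begin{lem}\label{lem:hash}
There is a map $h$ from types to messages such that every frame has a non-plain candidate $V$ whose correct message is $h(\tp(V))$.
\end{lem}
\begin{proof}
Fix a frame $(B,T,c,i)$, a concept $c'$, and a word $\omega$. Assume that $c'=c$ or that $\omega$ is alternating. We claim that $c'[V]$ is a prefix of $\omega$ for at most $3^r$ candidates $V$. Build $V$ by scanning $B$ from left to right. When we reach a pair $x<y$, the earlier choices determine the current position in $\omega$. If $c'(x)\neq c'(y)$, at most one of the choices $\{x\}$ and $\{y\}$ is possible. If $c'(x)=c'(y)$, then $c'\ne c$, so $\omega$ is alternating and the choice $\{x,y\}$ is impossible. In both cases at most three of the four choices remain, which proves the claim.

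Since $|\tp(B)|\le\Phi$, at most $3^r\Phi$ candidates are plain. Since $c[V]\in\tp(V)$, at most $3^r\Phi$ candidates have any given type. Therefore the non-plain candidates have at least $(4/3)^r/\Phi-1$ distinct types. We have $(4/3)^{99}>2^{41}>8(199\,\mathrm{e})^4$, so $(4/3)^r\ge2\cdot4^k\Phi^4$, and the number of these types is at least $2\cdot4^k\Phi^3-1$.

Choose the values of $h$ independently and uniformly at random. Considering one non-plain candidate of each type, we see that the conclusion fails for our frame with probability at most
\[
\Big(1-\frac1{4^k\Phi}\Big)^{2\cdot4^k\Phi^3-1}\le\exp(1-2\Phi^2).
\]
This event depends on the frame only through $\tp(B)$, $c[B]$, the positions of $T$ in $B$, and $i$. These data can be written as $\Phi+3$ binary words of length at most $n$. As $\Phi\ge n+1\geq200$, they take at most $2^{(n+1)(\Phi+3)}\le2^{2\Phi^2}$ values. Finally, $2^{2\Phi^2}\exp(1-2\Phi^2)<1$, so some $h$ works for all frames.
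\end{proof}

\section{Main results}\label{sec:res}

We can now state the two results of the paper.

\begin{thm}\label{thm:upper}
The topes of every COM of VC-dimension $d$ have an unlabeled sample compression scheme of size at most $200d$.
\end{thm}

\begin{thm}\label{thm:lower}
There is an ample class, and hence a COM, that has no proper unlabeled sample compression scheme of any size.
\end{thm}

Theorem~\ref{thm:upper} is trivial for $d=0$. For $d\geq1$ it follows from Theorem~\ref{thm:ckp} and Proposition~\ref{prop:convert} below, with $k=d$.

Theorem~\ref{thm:lower} is obtained in two steps. Proposition~\ref{prop:pair} gives ample classes $\D\subseteq\C$, with $\D$ coming from a convex cone, such that no decoder of $\C$ sends all the sets shattered by $\D$ into $\D$. Proposition~\ref{prop:force} combines many copies of $\C$ into an ample class $\E$, any decoder of which would induce such a decoder on one of the copies. Hence $\E$ has no decoder, which proves the theorem. Passing from a relative obstruction to an absolute one by the pigeonhole principle is the strategy of Duval, Goeckner, Klivans, and Martin \cite{DGKM} in their counterexample to the partitionability conjecture. Our obstruction and our gluing are different from theirs.

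\begin{prop}\label{prop:convert}
Let $k\ge1$ and $\vc(\C)\le k$. If $\C$ has a labeled scheme with kernel size at most $k$ and side information $I$, where $|I|\le2^k$, then $\C$ has an unlabeled scheme of size $200k$.
\end{prop}
\begin{proof}
Let $(\kappa,\rho)$ be the labeled scheme. Order $U$ linearly and take $h$ from Lemma~\ref{lem:hash}. Define $\beta$ in the following way:
\begin{enumerate}[(i)]
\item If $V$ is plain, then $\beta(V)=\step(V)$.
\item If $V$ is not plain and $|V|\le n$, let $h(\tp(V))=(J,t,i)$. Let $s'$ be the sample that gives the signs $t$ to the elements of $V$ in the positions $J$, and is zero elsewhere. Put $\beta(V)=\rho(s',i)$.
\end{enumerate}
Where these rules do not define a value, choose one arbitrarily.

Let $s\le c\in\C$, and let $A(s)$ be the set of sign changes from Section~\ref{sec:intro}. The word $c[A(s)]$ is alternating and starts with $+$, so $A(s)$ is plain. If $|A(s)|\le200k$, put $\alpha(s)=A(s)$. Then $s\le\beta(\alpha(s))$ by (i).

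Otherwise let $\kappa(s)=(s',i)$ and $T=\underline{s'}$. Split the first $200k$ elements of $A(s)$ into $100k$ successive pairs. Each pair has opposite signs in $c$, and the closed intervals of $U$ spanned by the pairs are disjoint. Hence at least $99k$ of these intervals avoid $T$. Let $B$ be the union of $T$ and $99k$ corresponding pairs. Then $(B,T,c,i)$ is a frame with $B\subseteq\underline{s}$. Let $\alpha(s)$ be the candidate given by Lemma~\ref{lem:hash}. It has at most $199k$ elements, and (ii) gives $\beta(\alpha(s))=\rho(s',i)\ge s$.
\end{proof}

We turn to proper schemes. By an \emph{open cone} we mean a non-empty open subset of $\R^U$ that is closed under addition and under multiplication by positive scalars.

\begin{prop}\label{prop:force}
Let $K\subseteq\R^U$ be an open cone, $\D=\sgn(K)$, and let $\C\subseteq\{+,-\}^U$ be an ample class containing $\D$. There is an ample class $\E$ with the following property: if $\E$ has a decoder, then $\C$ has a decoder $\beta$ such that $\beta(N)\in\D$ for all $N\in\oX(\D)$.
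\end{prop}
\begin{proof}
Let $\oX(\D)=\{N_1,\dots,N_m\}$. By Lemma~\ref{lem:convex} there are points $x_1,\dots,x_m\in K$ such that $x_j$ has zero set $N_j$. Put $\Gamma=\{0,1,\dots,m\}^m$. For $e\in U$ and $g\in\Gamma$, define a copy of $e$ by
\[
e^g=\big(e,\ (g_j)_{j:\,e\notin N_j}\big).
\]
Let $\widehat U$ be the set of all the copies, and write $V^g=\{e^g\mid e\in V\}$ for $V\subseteq U$. The point of this definition is that $N_j^g$ does not depend on $g_j$. We identify each $U^g$ with $U$. The set
\[
\widehat K=\{f\in\R^{\widehat U}\mid f|_{U^g}\in K\text{ for all }g\in\Gamma\}
\]
is an open cone, since for $z\in K$ it contains the point $\widehat z$ given by $\widehat z(e^g)=z(e)$. Thus $\E_0=\sgn(\widehat K)$ is ample, and $\E_0|_{U^g}\subseteq\D$ for all $g$.

For $g\in\Gamma$, define $y_g\in\R^{\widehat U}$ by
\[
y_g(e^{g'})=\sum_{j:\,g'_j\neq g_j}x_j(e).
\]
This is well defined because $x_j(e)=0$ when $e\in N_j$. The vector $y_g$ vanishes on $U^g$, and for $g'\neq g$ its restriction to $U^{g'}$ is a non-empty sum of points of $K$, so it lies in $K$. Perturb $y_g$ outside $U^g$, keeping these properties, so that it has no zero coordinate there. Let $b_g$ be the sign vector of $y_g$ on $\widehat U\setminus U^g$. Then the following hold:
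\begin{enumerate}[(a)]
\item $\D\times\{b_g\}\subseteq\E_0$, where $\D$ is placed on $U^g$.

Indeed, if $z\in K$ has no zero coordinate, then $\widehat z+\lambda y_g\in\widehat K$ for all $\lambda>0$. This point equals $z$ on $U^g$, and for large $\lambda$ it has the signs $b_g$ elsewhere.
\item For all $c\in\{+,-\}^{U^g}$ and $g'\neq g$, the restriction of $(c,b_g)$ to $U^{g'}$ lies in $\D$.

Indeed, a small perturbation of $y_g$ on $U^g$ has the sign vector $(c,b_g)$, and its restriction to $U^{g'}$ is still in $K$.
\end{enumerate}
Define
\[
\E=\E_0\cup\bigcup_{g\in\Gamma}\big(\C\times\{b_g\}\big),
\]
where the term indexed by $g$ has $\C$ placed on $U^g$. Add these terms to $\E_0$ one at a time. By (a) and (b), just before the term of $g$ is added, the current class contains $\D\times\{b_g\}$ and restricts to $\D$ on $U^g$. So $\E$ is ample by Lemma~\ref{lem:glue}. Moreover, $\E|_{U^g}=\C$ for all $g$, and by (b) each concept of $\E$ has its restriction to $U^g$ outside $\D$ for at most one $g$.

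Let $\widehat\beta$ be a decoder of $\E$. For every $g$, the map $\beta_g(V)=\widehat\beta(V^g)|_{U^g}$ is a decoder of $\C$. Fix $j$ and all the coordinates of $g$ except $g_j$. The concept $\widehat\beta(N_j^g)$ is the same for all $m+1$ values of $g_j$, so $\beta_g(N_j)\notin\D$ for at most one of them. Hence at most $m(m+1)^{m-1}<|\Gamma|$ indices $g$ have $\beta_g(N_j)\notin\D$ for some $j$. Any other index gives the required decoder.
\end{proof}

It remains to find a pair for which such a decoder is impossible. The class $\C$ below is described by linear inequalities along a graph. We impose them only on small subtrees, so $\C$ is locally given by a convex set, which suffices for ampleness. The obstruction comes from the cycles of the graph.

\begin{prop}\label{prop:pair}
There are an open cone $K\subseteq\R^{100}$ and an ample class $\C$ containing $\D=\sgn(K)$, such that no decoder $\beta$ of $\C$ satisfies $\beta(N)\in\D$ for all $N\in\oX(\D)$.
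\end{prop}
\begin{proof}
Let $G$ consist of two vertices joined by three internally disjoint paths of length $17$. It has $50$ vertices, $51$ edges, and girth $34$. An \emph{arc} is an ordered pair $(v,u)$ of adjacent vertices. The universe $U$ has two elements $p_v,q_v$ for each vertex $v$, and distances involving elements are measured between the corresponding vertices of $G$. For an arc $(v,u)$ and $f\in\R^U$, put
\[
Z_{vu}=\{p_v,q_v,p_u\},\qquad \varphi_{vu}(f)=4f(p_v)-f(q_v)-f(p_u).
\]
With a constant $\varepsilon>0$ to be chosen, consider the inequalities
\begin{align}
f(e)+f(e')&<0 &&\text{if }\dist(e,e')\ge5,\label{eq:far}\\
\varphi_{vu}(f)+\varepsilon\big(f(q_u)+f(p_w)\big)&<0 &&\text{if $u\neq w$ are neighbors of $v$},\label{eq:path}\\
\varphi_{vu}(f)&<0 &&\text{if $(v,u)$ is an arc}.\label{eq:arc}
\end{align}

\noindent
\textbf{The class $\D$:}
For an arc $(v,u)$, start with $f_0(e)=-2^{\dist(v,e)}$ and define three points by raising some of its coordinates:
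\begin{enumerate}[(i)]
\item $f(p_v)=f(p_u)=0$ and $f(q_v)=f(q_u)=9$;
\item $f(p_v)=f(q_v)=0$, and $f(p_w)=1$, $f(q_w)=9$ for all neighbors $w$ of $v$;
\item $f(q_v)=f(p_u)=0$ and $f(q_u)=9$.
\end{enumerate}
These points satisfy \eqref{eq:far}: the raised coordinates are at most $9$ and lie within distance $1$ of $v$, while the coordinates at distance at least $4$ from $v$ are at most $-16$.

They also satisfy \eqref{eq:arc}. If $(x,y)$ is an arc and $j=\dist(v,x)$, then $\varphi_{xy}(f_0)\le-4\cdot2^j+2^j+2^{j+1}<0$. Raising coordinates other than $p_x$ does not increase $\varphi_{xy}$. If $p_x$ is raised and $f(q_x)=9$, then $\varphi_{xy}(f)\le4-9+4<0$. The only remaining case is $x=v$ in (ii), where $\varphi_{xy}(f)=-1$.

Fix $\varepsilon>0$ so small that these finitely many points, taken over all the arcs, satisfy \eqref{eq:path}. Let $K$ be the open cone defined by \eqref{eq:far}--\eqref{eq:arc}, and let $\D=\sgn(K)$. The points above vanish on the three pairs contained in $Z_{vu}$. So by Lemma~\ref{lem:convex}, $\D$ shatters every proper subset of $Z_{vu}$. On the other hand, \eqref{eq:arc} shows that no concept of $\D$ has the pattern
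\[
\sigma_{vu}:\qquad p_v\mapsto+,\quad q_v\mapsto-,\quad p_u\mapsto-.
\]

\noindent
\textbf{The class $\C$:}
A \emph{patch} is a non-empty set of vertices that induces a connected graph of diameter at most $16$. As the girth is $34$, a patch induces a tree and contains the unique shortest path of $G$ between any two of its vertices. Hence a non-empty intersection of two patches is a patch. Every ball of radius $8$ is a patch.

For a patch $\tau$, let $U_\tau=\{p_v,q_v\mid v\in\tau\}$. Let $K_\tau\subseteq\R^{U_\tau}$ be the open convex set defined by those inequalities \eqref{eq:far} and \eqref{eq:path} that involve only elements of $U_\tau$. We do not impose \eqref{eq:arc}. Let $\C_\tau$ be the class $\sgn(K_\tau)$, extended by $-$ outside $U_\tau$, and let $\C$ be the union of all the classes $\C_\tau$. By \eqref{eq:far}, the positive elements of a concept of $\C$, or of $\D$, are at pairwise distance at most $4$. In particular they lie in $U_\tau$ for some patch $\tau$, and restricting points of $K$ to $U_\tau$ shows that $\D\subseteq\C$.

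\begin{claim}\label{clm:local}
If $\tau$ is a patch and all the positive elements of $c\in\C$ lie in $U_\tau$, then $c\in\C_\tau$.
\end{claim}

We first show that for patches $\tau_0\subseteq\tau$, every $f\in K_{\tau_0}$ extends to a point of $K_\tau$ with negative new coordinates. It suffices to add one leaf $x$ to the tree. A leaf cannot play the role of $v$ in \eqref{eq:path}. Hence every new inequality either contains $q_x$ with a positive coefficient, or omits $q_x$ and contains $p_x$ with a positive coefficient. So we can choose $f(p_x)$, and then $f(q_x)$, sufficiently negative.

Now let $c\in\C_{\tau'}$ be given by $f\in K_{\tau'}$. If $c$ has a positive element, restrict $f$ to the patch $\tau\cap\tau'$ and extend it to $\tau$. If $c$ has none, start from negative values on a single vertex of $\tau$, where there are no inequalities, and extend. This proves the claim. It also shows that the all-minus concept lies in every $\C_\tau$.

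We deduce that $\C$ is ample. Let $W\neq\emptyset$ be shattered by $\C$, pick $e\in W$, and let $\tau$ be the ball of radius $8$ around the vertex of $e$. Since the all-plus pattern occurs on $W$, the set $W$ lies within distance $4$ of $e$. So every concept that is positive somewhere on $W$ has all its positive elements in $U_\tau$, and belongs to $\C_\tau$ by Claim~\ref{clm:local}. Together with the all-minus concept, these concepts shatter $W$. By Lemma~\ref{lem:convex}, $\C_\tau$ contains a $W$-cube, and hence so does $\C$.

The class $\C$ has three further properties. Here $u\ne w$ are neighbors of $v$.
\begin{enumerate}[(a)]
\item $\C$ shatters $\{p_v,q_v,p_u,q_u\}$, because the patch $\{v,u\}$ carries no inequality.
\item $\C$ shatters $\{p_v,q_v,p_u,p_w\}$. Indeed, for $\tau=\{w,v,u\}$, the point that vanishes on this set and has $f(q_u)=f(q_w)=-1$ lies in $K_\tau$, so Lemma~\ref{lem:convex} applies.
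\item No concept of $\C$ has the pattern $\sigma_{vu}$ and is positive on both $q_u$ and $p_w$. Indeed, if such a concept were in $\C_\tau$, then $v,u,w\in\tau$, and \eqref{eq:path} would be violated.
\end{enumerate}

\noindent
\textbf{The obstruction:}
Assume that $\beta$ is a decoder of $\C$ with $\beta(N)\in\D$ for all $N\in\oX(\D)$. Put $c_{vu}=\beta(Z_{vu})$. By (a), the pattern $\sigma_{vu}$ is realizable, so it occurs in $\beta(V)$ for some $V\subseteq Z_{vu}$. The proper subsets of $Z_{vu}$ are sent into $\D$, where this pattern does not occur. Hence $c_{vu}$ has the pattern $\sigma_{vu}$.

Assign the arc $(v,u)$ to the edge $vu$ if $c_{vu}(q_u)=-$, and to the vertex $v$ otherwise.

Suppose that both $(v,u)$ and $(u,v)$ are assigned to the edge $vu$. Then $c_{vu}$ and $c_{uv}$ are both negative on $q_v$ and $q_u$. This contradicts Lemma~\ref{lem:uso}, applied to the shattered set in (a) and $N=\{p_v,p_u\}$.

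Suppose that two arcs $(v,u)$ and $(v,w)$ are assigned to the vertex $v$. By (c), $c_{vu}$ and $c_{vw}$ are both negative on $p_u$ and $p_w$. This contradicts Lemma~\ref{lem:uso}, applied to the shattered set in (b) and $N=\{p_v,q_v\}$.

The assignment is therefore injective. But $G$ has $102$ arcs, and only $51+50=101$ edges and vertices. This contradiction finishes the proof.
\end{proof}

\subsection*{Representation maps and arbitrary classes}

A representation map of an ample class $\C$ is a bijection $\mu:\C\to\oX(\C)$ such that any two distinct concepts $c,c'$ differ on $\mu(c)\cup\mu(c')$. Such a map yields a proper unlabeled scheme \cite{CCMW}, and so do the reconstructible maps of \cite{Marc}. Hence Theorem~\ref{thm:lower} gives a negative answer to the question in \cite{CCMW} of whether every ample class has a representation map.

\begin{cor}
For every sufficiently large $d$, there is an ample class of VC-dimension $d$ with no proper unlabeled scheme, no representation map, and no reconstructible map.
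\end{cor}
\begin{proof}
Let $\E$ be the class from Theorem~\ref{thm:lower}. The product $\E\times\{+,-\}^j$ is ample and has VC-dimension $\vc(\E)+j$. A decoder of it would restrict to a decoder of $\E$.
\end{proof}

By \cite{MW}, these classes do have proper \emph{labeled} schemes of size $d$. So Proposition~\ref{prop:convert} cannot be made to preserve properness, even for ample classes. For improper schemes it applies to all classes.

\begin{cor}
Every class of VC-dimension $d\ge2$ has an unlabeled scheme of size $O(d^2\log^2d)$. Moreover, all classes have unlabeled schemes of size $O(d)$ if and only if all classes have labeled schemes with kernel size $O(d)$ and $O(d)$ bits of side information.
\end{cor}
\begin{proof}
Cai et al.\ \cite[Theorem~1.1]{Cai} prove that every class of VC-dimension $d$ has a labeled scheme with kernel size $O(d^2\log^2d)$ and $O(d\log^2d)$ bits of side information. Both statements now follow from Proposition~\ref{prop:convert}.
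\end{proof}

The worst-case size of an optimal unlabeled scheme for a COM of VC-dimension $d$ thus lies between $d$ and $200d$. We made no attempt to optimize the constant. The proof of Theorem~\ref{thm:lower} uses properness in an essential way, and it remains open whether every COM, or every ample class, has an improper unlabeled scheme of size exactly $d$.

\begin{thebibliography}{99}

\bibitem{BCK} H.-J. Bandelt, V. Chepoi, and K. Knauer, \emph{COMs: complexes of oriented matroids}, J. Combin. Theory Ser. A, 156 (2018), pp.~195--237.

\bibitem{BL} S. Ben-David and A. Litman, \emph{Combinatorial variability of Vapnik-Chervonenkis classes with applications to sample compression schemes}, Discrete Appl. Math., 86 (1998), pp.~3--25.

\bibitem{Cai} Y. Cai, V. Gupta, Y. Jiang, C. Liaw, A. Mehta, S. Moran, G. Velegkas, D. Wang, and M. K. Warmuth, \emph{Near-quadratic sample compression for all VC classes}, arXiv:2611.25011, 2026.

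\bibitem{CCMW} J. Chalopin, V. Chepoi, S. Moran, and M. K. Warmuth, \emph{Unlabeled sample compression schemes and corner peelings for ample and maximum classes}, J. Comput. System Sci., 127 (2022), pp.~1--28.

\bibitem{CKP} V. Chepoi, K. Knauer, and M. Philibert, \emph{Labeled sample compression schemes for complexes of oriented matroids}, arXiv:2110.15168.

\bibitem{Che} A. Chernikov, \emph{Proper sample compression schemes for VC classes}, arXiv:2611.40502, 2026.

\bibitem{DGKM} A. M. Duval, B. Goeckner, C. J. Klivans, and J. L. Martin, \emph{A non-partitionable Cohen--Macaulay simplicial complex}, Adv. Math., 299 (2016), pp.~381--395.

\bibitem{FW} S. Floyd and M. K. Warmuth, \emph{Sample compression, learnability, and the Vapnik-Chervonenkis dimension}, Mach. Learn., 21 (1995), pp.~269--304.

\bibitem{KW} D. Kuzmin and M. K. Warmuth, \emph{Unlabeled compression schemes for maximum classes}, J. Mach. Learn. Res., 8 (2007), pp.~2047--2081.

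\bibitem{Law} J. Lawrence, \emph{Lopsided sets and orthant-intersection by convex sets}, Pacific J. Math., 104 (1983), pp.~155--173.

\bibitem{LW} N. Littlestone and M. K. Warmuth, \emph{Relating data compression and learnability}, manuscript, 1986.

\bibitem{Marc} T. Marc, \emph{Unlabeled sample compression schemes for oriented matroids}, arXiv:2203.11535.

\bibitem{MW} S. Moran and M. K. Warmuth, \emph{Labeled compression schemes for extremal classes}, in Algorithmic Learning Theory, 2016; arXiv:1506.00165.

\bibitem{MY} S. Moran and A. Yehudayoff, \emph{Sample compression schemes for VC classes}, J. ACM, 63 (2016), Art.~21.

\bibitem{PT} D. P\'alv\"olgyi and G. Tardos, \emph{Unlabeled compression schemes exceeding the VC-dimension}, Discrete Appl. Math., 276 (2020), pp.~102--107.

\bibitem{RR} J. H. Rubinstein and B. I. P. Rubinstein, \emph{Unlabelled sample compression schemes for intersection-closed classes and extremal classes}, in Advances in Neural Information Processing Systems, 2022; arXiv:2210.05455.

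\bibitem{Sau} N. Sauer, \emph{On the density of families of sets}, J. Combin. Theory Ser. A, 13 (1972), pp.~145--147.

\bibitem{Sim} P. Simon, \emph{A Guide to NIP Theories}, Cambridge University Press, 2015.

\bibitem{SW} T. Szab\'o and E. Welzl, \emph{Unique sink orientations of cubes}, in Proc. 42nd IEEE Symposium on Foundations of Computer Science, 2001, pp.~547--555.

\end{thebibliography}

\end{document}
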